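\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\bV}{\mathbb V}
\newcommand{\bG}{\mathbb G}
\newcommand{\p}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Multi-solitons of NLS radiate]{Multi-solitons of nonlinear Schrödinger equations radiate at arbitrarily high speeds}
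\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multi-solitons, Nonlinear Schrödinger equations, Inelastic collisions}

\begin{abstract}
We study collisions of any number of solitons for $i\partial_tu+\Delta u+f(u)=0$ in dimensions two and three. Let $u$ be a bounded global solution converging exponentially to a sum of $N\ge2$ radial solitons as $t\to+\infty$. We prove that, as $t\to-\infty$, the mass of $u$ is not confined to any cone $|x|\le c|t|$. In particular, $u$ is not a multi-soliton of any kind for negative times. For stable solitons with a common frequency, this holds for all distinct velocities, positions and phases. Different frequencies and excited states are allowed under explicit lower bounds on the relative speeds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting of the problem}

Let $d\in\{2,3\}$. The equation under study is
\begin{equation}\label{nls}\tag{NLS}
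iu_t+\Delta u+f(u)=0,\qquad f(z)=g(|z|^2)z,\qquad (t,x)\in\R\times\Rd,
\end{equation}
with $g$ real-valued. A \emph{bound state} of frequency $\w_j>0$ is a non-zero $H^1$ solution of $-\Delta\Phi_j+\w_j\Phi_j=f(\Phi_j)$. It generates the \emph{solitons}
\[
R_j(t,x)=\Phi_j(x-v_jt-x_j)e^{i(\frac12v_j\cdot x-\frac14|v_j|^2t+\w_jt+\gamma_j)}.
\]
A \emph{multi-soliton} is a solution converging in $H^1$ to $R=\sum_{j=1}^NR_j$ as $t\to+\infty$, where $N\ge2$ and the $v_j$ are distinct.

Constructions of multi-solitons describe them only while the solitons are far apart. Since \eqref{nls} is reversible, finding their behavior as $t\to-\infty$ amounts to finding the outcome of a collision. The first question is whether a multi-soliton can be \emph{pure}, that is, asymptotic to a sum of solitons in both time directions.

\subsection*{History and known results}

Multi-solitons of \eqref{nls} were constructed by Merle \cite{Me}, Martel and Merle \cite{MM06}, and Côte, Martel and Merle \cite{CMM}. Côte and Le Coz \cite{CL} treated excited states with large relative speeds. All these solutions converge exponentially. For stable ground states, Côte and Friederich \cite{CF} proved uniqueness among solutions converging at a high polynomial rate.

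The multi-solitons of the one-dimensional cubic equation are pure \cite{ZS}, and this is expected to be special to integrable equations. Martel and Merle proved inelasticity for the quartic Korteweg--de Vries equation, first for two solitons in asymptotic regimes \cite{MM11a,MM11b} (see also Muñoz \cite{Mu}), then for an explicit range of speeds \cite{MM15}. They also treated the energy-critical wave equation in dimension five \cite{MM18}.

For \eqref{nls}, collisions have been described perturbatively: for fast solitons by Abou Salem, Fröhlich and Sigal \cite{AFS}, and in dimension one by Perelman \cite{Pe} (one small soliton) and Moutinho \cite{Mo} (two slow solitons). We know of no published result excluding pure multi-solitons of \eqref{nls} when $d\ge2$.

\subsection*{Statement of the results}

Set
\[
\w_\star=\min_j\w_j,\qquad v_\star=\min_{j\ne l}|v_j-v_l|,\qquad \rho=\max_j\,\sup\Re\operatorname{Sp}(L_j),
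\]
where $L_j=-i\Delta+i\w_j-i\,df(\Phi_j)$ is the (complexified) linearized operator. Our assumptions are the following.
\begin{itemize}
\item[(A1)] $g\in\mathcal C^\infty([0,+\infty))$ and $g(0)=0$. Near $0$, $g$ is analytic and non-constant.
\item[(A2)] $|s^2g'(s^2)|\le Cs^{p-1}$ for $s\ge1$, where $p\ge3$, and $p<5$ if $d=3$.
\item[(A3)] The $\Phi_j$ are real and radial, and $|\w_j-\w_l|<v_\star^2/32$ for all $j,l$.
\item[(A4)] $\rho<\sqrt{\w_\star}\,v_\star/4$.
\end{itemize}

\begin{thm}\label{main}
Assume (A1)--(A4) and $N\ge2$. Let $u$ be a solution of \eqref{nls} such that, for some $\beta>\rho$,
\[
\|u(t)-R(t)\|_{H^1}=O(e^{-\beta t})\quad\text{as }t\to+\infty.
\]
If $u$ is defined on $\R$ and bounded in $H^1$, then for every $c>0$
\[
\limsup_{t\to-\infty}\int_{|x|>c|t|}|u(t,x)|^2dx>0.
\]
\end{thm}

Nothing is assumed about the form of $u$ for negative times. A solution asymptotic to finitely many profiles moving at bounded speed is bounded and confined to a cone, so we get at once:

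\begin{cor}
No multi-soliton as in Theorem \ref{main} is pure. More generally, there are no $N'\ge1$, profiles $Q_l\in H^1$, phases $\vartheta_l(t)$ and curves $y_l(t)=O(|t|)$ such that
\[
\lim_{t\to-\infty}\Big\|u(t)-\sum_{l=1}^{N'}e^{i\vartheta_l(t)}Q_l(\cdot-y_l(t))\Big\|_{H^1}=0.
\]
\end{cor}

\begin{rmk}
For spectrally stable ground states ($\rho=0$) with a common frequency, (A3)--(A4) hold for all distinct velocities. This covers the cubic equation in $\R^2$, and the stable ground states of the planar cubic-quintic equation and of saturable equations.

Since $\rho$ depends only on the profiles, the theorem also applies to the solutions of \cite[Theorem 1]{CL} built on real radial excited states with arbitrary frequencies, once $v_\star$ is large. Indeed, their convergence rate is proportional to $v_\star$.
\end{rmk}

\begin{rmk}
We do not treat slow collisions of solitons with very different frequencies, slow collisions of unstable solitons, or non-radial profiles. The proof gives no lower bound on the radiated mass.
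\end{rmk}

\subsection*{Scheme of proofs and comments}

The tail of one soliton is scattered by another one. The scattered wave is scattered again by the other solitons, and so on. Each reflection keeps the spatial decay rate $\sqrt{\w_\star}$ and adds a relative speed $|v_j-v_l|$ to the speed of the wave. After enough reflections, the wave is too fast to have come from a given backward cone. This wave is exponentially smaller than many nonlinear terms, and two facts are needed to detect it.

First, all nonlinear terms, up to any exponential order, produce tails decaying strictly faster than $e^{-\sqrt{\w_\star}|x|}$ (Proposition \ref{expansion}). As in \cite[Section 3]{CL}, we build an approximate solution at arbitrary exponential order. Here it must contain all the interactions, so we only keep track of the complex frequencies which occur in it. We work in an expanding frame, reminiscent of Graf's vector field \cite{Gr}, in which the problem is adiabatic whatever the speeds. Complex times then act as an exterior complex scaling \cite{AC,Si}, and we truncate the adiabatic series optimally, in the spirit of \cite{Ne}.

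Second, the reflections never stop (Proposition \ref{active}). This is where $d\ge2$ is used. We exploit the singularity of the Born term at complex angles, an idea from scattering theory \cite{Le}; see \cite{Ak,GN} for related obstructions to elasticity and transparency. Reading inelasticity off exponential tails goes back to \cite{MM15}.

Section 2 deduces Theorem \ref{main} from these two propositions, which are proved in Sections 3 and 4. Appendix A shows that confinement implies exponential decay. Appendix B contains two linear lemmas.

\section{Inelasticity}

By rescaling we assume $\w_\star=1$. Set $a_0=v_\star/4$. Then $1\le\w_j<1+a_0^2/2$, and we may assume $\rho<\beta\le a_0$. We write
\[
\cP=i\partial_t+\Delta,\qquad F=f(u)-\sum_jf(R_j)=-\cP(u-R),\qquad \cV_jh=df(R_j).h,
\]
and $\cG h(t)=-i\int_t^\infty e^{i(t-s)\Delta}h(s)ds$, so that $-\cP\cG h=h$.

For $\Im k<0$, let $G_k(r)$ be the kernel of $(-\Delta-k^2)^{-1}$, namely $K_0(ikr)/2\pi$ or $e^{-ikr}/4\pi r$. Solving the radial equation from infinity as a Volterra equation shows that $\Phi_j(r)$ extends holomorphically to a half-plane $\Re r>r_0$, where
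\begin{equation}\label{tail}
\Phi_j(r)=c_jG_{-i\sqrt{\w_j}}(r)+O(e^{-3\sqrt{\w_j}\Re r}),\qquad c_j\ne0.
\end{equation}

By the local Cauchy theory \cite{Ca}, an $H^1$-bounded solution is bounded in $L^{p-1}([t,t+1],W^{1,r})$, uniformly in $t$, for some $r>d$. Apply the Gagliardo--Nirenberg inequality on unit cubes. This gives $\alpha\in(0,1)$ such that, for any $h$ with this bound and any Lipschitz weight $\varphi$,
\begin{equation}\label{GN}
\|e^{(1+\alpha)\varphi}(|h|^2+|h|^p)(t)\|_{L^2}\le C(t)\|e^{\varphi}h(t)\|_{L^2}^{1+\alpha},\qquad \sup_t\int_t^{t+1}C(s)ds<\infty.
\end{equation}

\subsection{The expanding frame}

Fix a large number $M$, the order of the expansion. We need a smooth convex function $b$ on $\Rd$, with bounded Hessian, whose gradient $B$ satisfies $B(y)=y+O(1)$ and
\[
B(y)=v_j\quad\text{for }|y-x_j|\le r_\star.
\]
The radius $r_\star$ depends on $M$ and is fixed in Section 3. To obtain $b$, translate time by a large $T$, so that $x_j$ becomes $x_j+Tv_j$, and mollify $\max_j(v_j\cdot y-T|v_j|^2/2)+\frac12(|y|-T^2)_+^2$.

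For $t\ge0$ we use the coordinate $y$ defined by $x=y+tB(y)$, with Jacobian $J(t,y)$. Set
\[
r_j=|B(y)-v_j|,\quad \Theta=\tfrac12b(y)+\tfrac t4|B(y)|^2,\quad \Theta_{y'}=\tfrac12b(y')+\tfrac12B(y')\cdot(x-y')-\tfrac t4|B(y')|^2 .
\]
Then $\partial_t\Theta+|\nabla\Theta|^2=0$ in the variables $(t,x)$. With $r=|B(y)-B(y')|$ we have
\begin{equation}\label{phase}
\Theta-\Theta_{y'}=tr^2/4+(\text{a real function of }y,y'\text{ which is }O(r+r^2)).
\end{equation}
Write $\Theta_j=\Theta_{x_j}$ and $x'=x-x_j-v_jt$. After changing $\gamma_j$, we have $R_j=e^{i\Theta_j+i\varphi_j}\Phi_j(x')$ with $\varphi_j=\w_jt+\gamma_j$.

Fix a function $\w(y)\in[1,\max\w_j]$, equal to $\w_j$ where $r_j\le a_0$, such that $|\w(y)-\w(y')|\le\frac{a_0}4|B(y)-B(y')|$. For $\s\in\C$ we call $a=-\Im\s$ its \emph{rate}. Define
\[
\Omega=\big\{(\s,y):\ a>a_0,\quad 1-2\w(y)-a^2/4<\Re\s<a^2/4-1\big\}.
\]
If $\s=k^2$ with $k=\varkappa-i\nu$ and $\varkappa,\nu>0$, the left and right inequalities read respectively
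\begin{equation}\label{LR}
(1+\nu^2)(1-\varkappa^2)<2\w(y)\qquad\text{and}\qquad\nu>1.
\end{equation}

\begin{defn}
A function $h$ defined for large $t$ is \emph{negligible} if $\|h(t)\|_{L^2}=O(e^{-Mt})$. It has \emph{exponents in} an open set $\mathcal O\subset\C\times\Rd$ if it is the sum of a negligible function and of
\begin{equation}\label{rep}
e^{i\Theta}\int_\C e^{-i\s t}m(\s,y)\,dA(\s),
\end{equation}
where $m$ is bounded with compact support in $\mathcal O$, and $dA$ is area measure. It is \emph{subcritical} if it has exponents in $\Omega$. It is \emph{critical} if it has exponents in every neighborhood of $\overline\Omega$.
\end{defn}

By the mean value property, finite measures in $\s$ and polynomial factors in $t$ may be allowed in \eqref{rep}. If $h$ equals \eqref{rep} with positive rates, we absorb $J$ into a new density $\tilde m$ and superpose uniformly moving point sources. This gives
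\begin{equation}\label{green}
\cG h(t,x)=\iint e^{i\Theta_{y'}-i\s t}\,G_k(|x-y'-tB(y')|)\,\tilde m(\s,y')\,dA(\s)\,dy',\qquad k^2=\s .
\end{equation}
Thus $\nu$ is the spatial decay rate of the wave emitted by the exponent $\s$.

\subsection{Reflected waves}

Let $W_j=g'(\Phi_j^2)\Phi_j^2$, $V_j=g(\Phi_j^2)+W_j$, and
\[
\bV_j=\begin{pmatrix}V_j&W_j\\W_j&V_j\end{pmatrix},\qquad H_j(\s)=\begin{pmatrix}-\Delta-\s&0\\0&-\Delta+2\w_j+\s\end{pmatrix}-\bV_j.
\]
By the definition of $\rho$, $H_j(\s)$ is invertible when $a>\rho$. Set $k_\ell=\ell/2-i$. For $\ell\ge v_\star$, $k$ near $k_\ell$, and $\theta\in\C^d$ near the real unit sphere with $\theta^2=1$, define
\[
\psi=H_j(k^2)^{-1}\bV_j\binom{e^{-ik\theta\cdot x}}0,\qquad
\phi=\bV_j\Big(\binom{e^{-ik\theta\cdot x}}0+\psi\Big),
\]
with components $\psi^\pm,\phi^\pm$. The \emph{scattering amplitude} is
\[
T_j(k,\tilde\theta,\theta)=\int e^{ik\tilde\theta\cdot x}\phi^+(x)\,dx .
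\]
It is defined for $\tilde\theta$ near $\theta$, and continues holomorphically to all $\tilde\theta$ near the real sphere (Lemma \ref{amplitude}). For $c\in\C$ put
\begin{gather*}
E_j(k,\theta)=e^{i\Theta_j-ik^2t-ik\theta\cdot x'},\\
\Psi_j(c,k,\theta)=e^{i\Theta_j}\Big(ce^{-ik^2t}\psi^+(x')+e^{2i\varphi_j}\,\overline{ce^{-ik^2t}\psi^-(x')}\Big).
\end{gather*}
Then $-\cP\Psi_j=\cV_j(cE_j+\Psi_j)$. So $\Psi_j$ is the wave scattered by $R_j$ from the plane wave $cE_j$.

Let $l\ne j$ and write $v_l-v_j=ve$ with $|e|=1$, $v>0$. For $\xi\in e^\perp$ set
\[
P(k,\xi)=(k-i|\xi|^2)e+\sqrt{2ik+|\xi|^2}\,\xi,
\]
so that $P^2=k^2$. For $x\cdot e>0$ we have Weyl's formula
\begin{equation}\label{weyl}
G_k(|x|)=(2\pi)^{1-d}\int_{e^\perp}e^{-iP(k,\xi)\cdot x}(2ik+|\xi|^2)^{\frac{d-3}2}d\xi .
\end{equation}
For imaginary $k$ this is Fourier inversion on $e^\perp$ after a change of variable. It extends analytically in $k$ and $x$. Define $k',\theta'$ by
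\begin{equation}\label{next}
k'^2=(k+v/2)^2-iv|\xi|^2,\qquad\Im k'<0,\qquad k'\theta'=P+ve/2 .
\end{equation}
Then $(2\pi)^{1-d}(2ik+|\xi|^2)^{\frac{d-3}2}E_j(k,P/k)=n(k,\xi)E_l(k',\theta')$, where $n$ is holomorphic and non-zero for small $\xi$.

A \emph{path} is a sequence $\p=(j_0,\dots,j_m)$ with $\w_{j_0}=1$ and $j_{i}\ne j_{i-1}$. Its length is $\ell_\p=\sum|v_{j_i}-v_{j_{i-1}}|$. We only use the finitely many paths with $\ell_\p\le M+1$.

To each path we attach functions $k_\p,\theta_\p,c_\p$ of $\boldsymbol\xi=(\xi_1,\dots,\xi_m)$, holomorphic near $0$. If $m=0$, then $k_\p=-i$, and the product $c_\p T_{j_0}$ stands for the constant $c_{j_0}e^{i\gamma_{j_0}}$. If $\p'$ is obtained by appending $l$ to a path $\p$ ending at $j$, then $(k_{\p'},\theta_{\p'})$ is given by \eqref{next} with $k=k_\p$, and
\[
c_{\p'}=c_\p\,T_j(k_\p,P/k_\p,\theta_\p)\,n(k_\p,\xi).
\]
By \eqref{next} and induction,
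\begin{equation}\label{kp}
k_\p=k_{\ell_\p}+O(|\boldsymbol\xi|^2),\qquad\Im k_\p\le-1-|\boldsymbol\xi|^2/C .
\end{equation}
All integrals in $\boldsymbol\xi$ are over $\{\max|\xi_i|<\e\}$, with $\e$ small. For $m\ge1$, the incident and scattered waves are
\[
I_\p=\int c_\p E_{j_m}(k_\p,\theta_\p)\,d\boldsymbol\xi,\qquad w_\p=\int\Psi_{j_m}(c_\p,k_\p,\theta_\p)\,d\boldsymbol\xi .
\]
Let $w_c$ be the sum of the $w_\p$.

\begin{prop}[Expansion]\label{expansion}
For $\e$ small enough, $\cP w_c$ is critical, and for large $t$
\[
F=-\cP w_c+F_1+F_2,
\]
where $F_1$ is of the form \eqref{rep} with support in $\Omega$, and $e^{(M-1)t}F_2\in L^1_tL^2_x$.
\end{prop}

Several paths may end at the same soliton with the same length. We measure their total contribution by
\[
S_{j,\ell}(\lambda,\theta)=\sum_{\p\text{ ends at }j,\ \ell_\p=\ell}\int c_\p\,T_j(k_\p,\theta,\theta_\p)\,e^{-i\lambda(k_\p-k_\ell)}d\boldsymbol\xi .
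\]
By \eqref{kp} and Laplace's method, $S_{j,\ell}\sim\sum_{m\in\mathbb N/2}\lambda^{-m}s_m(\theta)$ as $\lambda\to+\infty$. The $s_m$ are analytic on the sphere, and the expansion can be differentiated. We call $(j,\ell)$ \emph{active} if some $s_m$ is not identically zero. By \eqref{tail}, $(j,0)$ is active when $\w_j=1$.

\begin{prop}[Reflections never stop]\label{active}
If $(j,\ell)$ is active, $l\neq j$ and $\ell'=\ell+|v_l-v_j|\le M+1$, then $(l,\ell')$ is active.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

Suppose that the conclusion fails. By Proposition \ref{decay}, there are $s_1\in(0,1)$ and $c>\max|v_j|$ such that the following holds for $s_0=s_1$:
\begin{equation}\label{B}
e^{s|x|-a|t|}u\in L^\infty(\R,L^2)\qquad\text{whenever }0<s<s_0,\ a>cs .
\end{equation}
Fix a non-empty open set $\mathcal U$ of unit vectors whose closure avoids the directions of all the $v_j-v_l$. Let $A=6c$. Take $L$ large, depending on $s_1$, $c$, $\alpha$ and $\mathcal U$, and set $M=2L+A+2$. Let $t_0$ be large, and let $\chi(t)$ be a smooth function equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$.

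\subsubsection*{Step 1: Sharp decay}

We show that \eqref{B} holds with $s_0=1$. Assume it for some $s_0\in[s_1,1]$. By \eqref{GN},
\begin{equation}\label{F1}
e^{s|x|-a|t|}F\in L^1(\R,L^2)\qquad\text{for }0<s<(1+\alpha)s_0,\ a>cs .
\end{equation}
Since $L$ is large, this implies
\begin{equation}\label{F2}
e^{s|x|+At}\one_{|B|>L}F\in L^1((t_0,\infty),L^2)\qquad\text{for }s\le(1+\alpha/2)s_0 .
\end{equation}
By the choice of $M$, the restrictions to $\{|B|\le L\}$ of $F_2$ and of negligible functions satisfy the same bound.

Let $s_2<\min(1,(1+\alpha/2)s_0)$. By Proposition \ref{expansion}, $\one_{|B|\le L}(F-F_2)$ differs by a negligible function from some $F_0$ of the form \eqref{rep}, with $\nu>s_2$ and rates above $a_0/2$. By \eqref{green},
\[
|\cG F_0|\le Ce^{-a_0t/3}e^{-s_2(|x|-Lt)_+}.
\]
Apply Lemma \ref{division}, in each direction $\theta$, to $u-R-\chi\cG F_0$ with $\Gamma=\{0<s<s_2,\ cs<a<A\}$. The source is controlled by the bounds above. The function itself is controlled for small $(s,a)\in\Gamma$, by \eqref{B} and the exponential convergence. We obtain \eqref{B}, with $s_2$ in place of $s_0$, for $t\le t_0+1$.

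Next apply Lemma \ref{division} to $\chi(u-R)$ with $\Gamma=\{0<s<s_2,\ a<-cs\}$, using \eqref{F1}. This gives the same bound for $t\ge t_0+1$. After finitely many iterations we reach $s_0=1$.

\subsubsection*{Step 2: Fast waves are not active}

Let $2c<\ell\le4c$, $\theta\in\mathcal U$, and fix $j$. Put $\zeta=v_j/2-k\theta$, where $k$ ranges over a neighborhood of the segment $\{\ell/2-is:0<s\le1\}$. On this segment,
\[
|e^{it\zeta^2-i\zeta\cdot x}|=e^{s\theta\cdot x+at},\qquad a=s(\ell-\theta\cdot v_j)\in(cs,5cs).
\]
Since $F=-\cP(u-R)$, integration by parts gives, for small $s$,
\begin{equation}\label{zero}
\iint_{\R\times\Rd}e^{it\zeta^2-i\zeta\cdot x}F\,dx\,dt=0 .
\end{equation}
We continue this identity in $k$ up to $k_\ell$.

By \eqref{F1} and \eqref{F2}, the regions $t<t_0$ and $|B|>L$ give functions holomorphic near the whole segment. So does $F_2$ on $\{|B|\le L\}$. For $F_1$, integration in $t$ at fixed $y$ produces powers of $((\zeta-B(y)/2)^2-\s)^{-1}$. These are holomorphic too, because $\nu>1$ and
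\begin{equation}\label{sqrt}
|\Im\sqrt{Z^2}|\le|\Im Z|\qquad(Z\in\C^d),
\end{equation}
with equality only if $\Re Z$ and $\Im Z$ are collinear.

There remains $-\cP w_c$. For a path ending at $l$, with $e=\theta_\p(0)$, we have
\[
|\phi(x')|\le Ce^{-2|x'|}\big(1+e^{-e\cdot x'+C\e|x'|}\big),
\]
and $|\theta-e|$ stays away from $2$. For $\e$ small we may therefore add back the region $|B|>L$, at the cost of a holomorphic term. Integration in $t$ now produces the denominators
\[
(\zeta-v_l/2)^2-k_\p^2\qquad\text{and}\qquad(\zeta-v_l/2)^2+2\w_l+\bar k_\p^2 .
\]
The second has positive real part. By \eqref{kp} and \eqref{sqrt}, the first vanishes on the segment only if $s=1$, $l=j$ and $\ell_\p=\ell$.

For these paths, write the integrand as a holomorphic numerator divided by $k-k_\p$. Multiply by $2ke^{i\zeta\cdot x_j}$ and replace $k$ by $k_\p$ in the numerator; this changes the result by a holomorphic function. Hence \eqref{zero} shows that
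\[
\sum_\p\int\frac{c_\p T_j(k_\p,\theta,\theta_\p)}{k-k_\p}\,d\boldsymbol\xi=-i\int_0^\infty e^{-(1-s)\lambda}S_{j,\ell}(\lambda,\theta)\,d\lambda
\]
is holomorphic at $s=1$. A first non-zero coefficient $s_m(\theta)$ would make a high derivative blow up as $s\uparrow1$. So all the $s_m$ vanish on $\mathcal U$, and $(j,\ell)$ is not active.

On the other hand, all the distances $|v_j-v_l|$ are smaller than $2c$. Repeated use of Proposition \ref{active} thus yields an active pair with $2c<\ell\le4c$. This contradiction proves Theorem \ref{main}.\qed

\section{Expansion at arbitrary exponential order}

This section proves Proposition \ref{expansion}.

\subsection{Complex times}

For $\Im\s<0$, define $k,k_-$ in the lower half-plane by $k^2=\s$ and $k_-^2=-2\w_j-\s$. Set
\begin{gather*}
\nu_j(\s)=\min(|\Im k|,|\Im k_-|),\qquad K_j=\{\nu_j\ge1,\ a_0\le a\le M+2\},\\
\Sigma_j(\s)=\{t\in\C:\Im(kt)\le0,\ \Im(k_-t)\le0\}.
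\end{gather*}
Where $r_j\le a_0$, the set $\Omega$ is $\{\nu_j>1,\ a>a_0\}$. The sets $K_j$ are compact. We can therefore fix $\tau_0\ge4/a_0$ such that $\Sigma_0=\{|\Im t|\le\tau_0\Re t\}$ contains $\Sigma_j(\s)$ for all $j$ and all $\s\in K_j$.

For $t\in\Sigma_0$, let $D(t,y,y')$ be the square root of $(y-y'+t(B(y)-B(y')))^2$. By convexity of $b$, $D^2$ is a combination of $1,t,t^2$ with non-negative coefficients. Hence $\arg D$ lies between $0$ and $\arg t$. With $r=|B(y)-B(y')|$, we also get
\begin{equation}\label{D}
\Re D\simeq|D|\simeq D(|t|,y,y'),\qquad D=tr+O(1+r),\qquad|J(t,y)|\le J(|t|,y).
\end{equation}
The constants in the first relation depend only on $\tau_0$. We fix $r_\star$ so large that $\Re D(t,y,x_j)>r_0$ whenever $|y-x_j|\ge r_\star$. For the other $y$, $D(t,y,x_j)$ does not depend on $t$. Thus $\Phi_j(x')$ and $\bV_j(x')$ are holomorphic in $t\in\Sigma_0$ at fixed $y$.

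For a sector $\Sigma$, let $\Sigma^*=\{\s:\Im(\s t)\le0\text{ for all }t\in\Sigma\}$.

\begin{lem}\label{sector}
Let $\Sigma\subset\Sigma_0$ be a sector containing $\R_+$ in its interior, and let $K\subset\C$ be compact and convex. Let $h$ be Banach-valued and holomorphic for large $t\in\Sigma$, with $\|h(t)\|\le C\max_{\s\in K}|e^{-i\s t}|$. Then, for large real $t$,
\[
h(t)=\int e^{-i\s t}m(\s)dA(\s)+O(e^{-(M+1)t}),
\]
with $m$ bounded and compactly supported in any prescribed neighborhood of $K+\Sigma^*$.
\end{lem}

\begin{proof}
Rotating the ray of integration continues $\int_{T}^\infty e^{i\s t}h(t)dt$ to the complement of $K+\Sigma^*$. At positive distance from this set it is $O(e^{T|\Im\s|})$. Move the contour of the inversion formula to the boundary of a small neighborhood of $K+\Sigma^*$, and discard the part where $a\ge M+1$.
\end{proof}

We shall also use the following consequence. Consider a bounded set of $y$, on which $e^{-i\Theta-it}h$ is holomorphic and of exponential type between the rays $\Im t=\pm\tau_\pm\Re t$. Then $h$ is subcritical on this set provided that, on the two rays,
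\begin{equation}\label{rays}
|e^{-i\Theta-it}h|\le Ce^{-A_\pm\Re t}\quad\text{with }A_\pm>\max(a_0,1/\tau_\pm).
\end{equation}
Indeed, by Phragmén--Lindelöf and Lemma \ref{sector}, the exponents are arbitrarily close to the set $\{a\mp\tau_\pm\Re(\s+1)\ge A_\pm\}$. On this set, $a>a_0$ and $|\Re(\s+1)|<a^2/4$.

Fix $\delta=\min(a_0/2,1/\tau_0)$, and write $\cV_j^{\delta'}=\one_{r_j\le\delta'}\cV_j$. In the next statements, a lower bound on rates is understood up to an arbitrarily small loss.

\begin{lem}[Products]\label{products}
Let $h$ be critical and let $h_1$ be subcritical with rates at least $a$. Assume that both are $O(e^{-a_0t/2})$ in $L^\infty$, and let $0<\delta'\le\delta$. Then the functions
\[
(\cV_j-\cV_j^{\delta'})h\qquad\text{and}\qquad f(R+h)-\sum_jf(R_j)-\sum_j\cV_j^{\delta'}(R-R_j+h)
\]
are subcritical. The function $f(R+h+h_1)-f(R+h)-\sum_j\cV_j^\delta h_1$ is subcritical with rates at least $a+\delta$. Finally, $\cV_j$ preserves subcriticality and lower bounds on rates.
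\end{lem}

\begin{proof}
Use the variable $z=\s+\w(y)$. The fiber of $\Omega$ is then
\[
\Omega_y=\{a>a_0,\ |\Re z|<a^2/4+\w(y)-1\}.
\]
Let $\Lambda=\{a\ge0,\ |\Re z|\le(a^2+a_0a)/4\}$, which contains $\Sigma_0^*$. Since $\w(y)-1<a_0^2/2$,
\begin{equation}\label{sums}
\Lambda+\Lambda\subset\Lambda,\qquad\overline{\Omega_y}+(\Lambda\setminus\{0\})\subset\Omega_y,\qquad\overline{\Omega_y}+\overline{\Omega_y}\subset\Omega_y .
\end{equation}

The soliton $R_j$ is negligible for large $|y|$. For bounded $y$, \eqref{tail}, \eqref{phase} and \eqref{D} show that $e^{-i\Theta}R_j$ equals $e^{-it(r_j/2-i\sqrt{\w_j})^2}$ times a bounded holomorphic function on $\Sigma_0$. By Lemma \ref{sector}, its exponents $z$ are arbitrarily close to $\Lambda\cap\{a\ge r_j\}$. Where $r_j\ge a_0$, it is critical, and it is subcritical there if $\w_j>1$. Likewise, each function $g^{(n)}(\Phi_j^2)$ shifts exponents by elements arbitrarily close to $\Sigma_0^*$.

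Expand $f$ by Taylor's formula, around $R_j$ where $r_j\le a_0$ and around $0$ elsewhere. At high order the remainder is negligible. By gauge invariance the numbers $z$ add in each monomial, a conjugate factor contributing $-\bar z$. The assertions now follow from \eqref{sums}.
\end{proof}

\begin{lem}[Free propagation]\label{free}
The operator $\cG$ preserves criticality, subcriticality and lower bounds on rates. Let $h$ be critical, and consider the $y$ such that $|B(y)-B(y')|\ge r>0$ for all $y'$ in the support of $h$. There, the rates of $\cG h$ exceed the lower bound for $h$ by $r$. If moreover the exponents of $h$ satisfy $\nu\ge\nu_0>1$, then $\cG h$ is subcritical there.
\end{lem}

\begin{proof}
By \eqref{green}, $\cG h$ is negligible for large $|y|$. For bounded $y$, use \eqref{phase} and \eqref{D}. The integrand in \eqref{green} is $e^{i\Theta}e^{-it(k+r/2)^2}$, with $r=|B(y)-B(y')|$, times a holomorphic function on $\Sigma_0$ bounded by $C(1+|y-y'|^{-1})$.

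So, up to adding $\Sigma_0^*$, $\varkappa$ is replaced by $\varkappa+r/2$ and $\nu$ is unchanged. The rate $2\varkappa\nu$ increases by $\nu r$. The quantity $(1+\nu^2)(1-\varkappa^2)$ decreases by at least $2\varkappa\nu r$, whereas $2\w$ changes by at most $a_0r/2$. We conclude with \eqref{LR}.
\end{proof}

\subsection{The linearized equation around one soliton}

For $\s\in K_j$ and $t\in\Sigma_j(\s)$, let $\bG(t)$ be the operator with kernel $\operatorname{diag}(G_k(D),G_{k_-}(D))J(t,y')$. Set
\[
\eta(t)=\min(-\Im(kt),-\Im(k_-t))/|t| .
\]
Since $\arg D$ lies between $0$ and $\arg t$,
\begin{equation}\label{kernel}
|G_k(D)|+|G_{k_-}(D)|\le C(1+|D|^{-1})e^{-\eta(t)|D|/C}.
\end{equation}

\begin{lem}\label{det}
For $\mu>0$ small, $(1-\bV_j\bG(t))^{-1}$ exists on $L^2(e^{2\mu D(|t|,y,x_j)}J(|t|,y)dy)$. It is holomorphic in $t$, and bounded uniformly for $\s\in K_j$, $t\in\Sigma_j(\s)$, $|t|\ge1$.
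\end{lem}

\begin{proof}
By \eqref{D}, \eqref{kernel} and $d\le3$, the operators $Q(t)=\bV_j\bG(t)$ have uniformly bounded Hilbert--Schmidt norms. The regularized determinant $\det_2(1-Q(t))$ does not depend on the weight, and it is holomorphic in $t$.

For real $t$, the operators $Q(t)$ differ only by a change of variables. The determinant is therefore independent of $t$. It is continuous in $\s$, and non-zero since $H_j(\s)$ is invertible. We conclude with Carleman's inequality \cite[XI.6]{DS}:
\[
\|(1-Q)^{-1}\|\le|{\det}_2(1-Q)|^{-1}\exp\big(\tfrac12(1+\|Q\|_{HS}^2)\big).\qedhere
\]
\end{proof}

\begin{prop}\label{leg}
Let $S$ be subcritical, supported in $\{r_j\le2\delta\}$, with rates at least $a$. Then there is $S'$ of the form \eqref{rep}, with the same three properties, such that $S'-S-\cV_j^\delta\cG S'$ is negligible.
\end{prop}

\begin{proof}
We solve $-(\cP+\cV_j^\delta)h=S$, up to a negligible error, with $h=e^{i\Theta}(U^++e^{2i\varphi_j}\overline{U^-})$. Let $\mathsf s=\operatorname{diag}(1,-1)$. In the variables $(t,y)$ it suffices to solve
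\begin{equation}\label{system}
\mathcal LU:=-i\mathsf s\,\partial_tU+(H_j(0)+\mathcal M(t))U=(e^{-i\Theta}S,0).
\end{equation}
Here $H_j(0)$ acts in $x'$. The multiplication operator $\mathcal M$ collects $\Delta\Theta$, the part of $\bV_j$ where $r_j>\delta$, and the terms $\one_{r_j\le\delta}W_j(e^{\mp2i(\Theta-\Theta_j)}-1)$. By \eqref{phase}, \eqref{D} and the choice of $\delta$, it is holomorphic and $O(1/|t|)$ on $\Sigma_0$.

We work in $X=\langle y\rangle^{-d}L^\infty$. By \eqref{kernel} and Lemma \ref{det}, the operator $\bG+\bG(1-\bV_j\bG)^{-1}\bV_j\bG$ has norm at most $C\eta^{-\kappa}$ on $X$, for a fixed $\kappa\ge1$. A Neumann series then continues $\cR(t)=(H_j(\s)+\mathcal M(t))^{-1}$ holomorphically to $\{\eta>\eta_0,\ |t|>T(\eta_0)\}$, for any $\eta_0>0$. There we have
\[
\|\cR(t)\|\le C\eta(t)^{-\kappa},
\]
with $C$ independent of $\eta_0$ and of $\s\in K_j$.

\begin{claim}\label{step}
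Let $\s\in K_j$, $m\in X$, and let $\gamma>0$ be small. There is $U$ such that, up to $O(e^{-(M+1)t})$ in $X$, both $U$ and $\mathcal LU-e^{-i\s t}m$ are integrals of $e^{-i\s't}$ with coefficients in $X$, over exponents satisfying
\[
\nu_j(\s')\ge\nu_j(\s)-C\gamma^{1+1/\kappa},\qquad-\Im\s'\ge-\Im\s-C\gamma^{1+1/\kappa}.
\]
For $\mathcal LU-e^{-i\s t}m$ we have in addition $-\Im\s'\ge-\Im\s+\gamma/2$.
\end{claim}

The construction below is linear in $m$, continuous in $\s$ and uniform on $K_j$, so it can be integrated in $\s$. Apply the claim $O(M/\gamma)$ times, until all the rates of the error exceed $M+1$. The total loss in $\nu_j$ and in the rates is $O(\gamma^{1/\kappa})$, which is as small as we wish.

Since $\nu_j$ is invariant under $\s\mapsto-2\w_j-\bar\s$, the function $S+\cV_j^\delta h$ is subcritical. Let $S'$ be its part of the form \eqref{rep}. Then $h-\cG S'$ is negligible, and the proposition follows.
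\end{proof}

\begin{proof}[Proof of Claim \ref{step}]
Take $U=e^{-i\s t}\cR Z$. The error is $e^{-i\s t}\mathcal E(Z)$, where
\[
\mathcal E(Z)=Z-i\mathsf s\,\partial_t(\cR Z)-m .
\]
Let $Z_0=m$ and $Z_{n+1}=i\mathsf s\,\partial_t(\cR Z_n)$. Then $\mathcal E(\sum_{i<n}Z_i)=-Z_n$. Cauchy's estimates on $n$ nested discs of radius comparable to $\eta|t|$ give
\[
\|Z_n(t)\|\le\Big(\frac{C_1n}{|t|\eta(t)^{\kappa+1}}\Big)^n\|m\|\qquad\text{on }\Sigma'=\{\eta>2\eta_0,\ |t|>2T(\eta_0)\}.
\]
Let $n_*(t)=|t|\eta(t)^{\kappa+1}/(2eC_1)$, a Lipschitz function. Put $\tilde Z=\sum_n\chi_0(n/n_*)Z_n$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. Then $\tilde Z$ is bounded and $\bar\partial\tilde Z=O(e^{-n_*})$.

We now make $\tilde Z$ holomorphic. By Young's inequality, $n_*\ge|t|(\gamma\eta-C\gamma^{1+1/\kappa})$. Hence, with $\gamma'=C_2\gamma^{1+1/\kappa}$, $\zeta_+=\gamma k+i\gamma'$ and $\zeta_-=\gamma k_-+i\gamma'$,
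\[
e^{-n_*(t)}\le e^{-\gamma'\Re t/2}\,\varpi(t),\qquad\varpi(t):=\max_\pm|e^{-i\zeta_\pm t}| .
\]
Split $\Sigma'$ into $\Sigma'_\pm$ according to where the maximum is attained, and set
\[
Z(t)=\tilde Z(t)-\sum_\pm\frac1\pi\int_{\Sigma'_\pm}\frac{e^{-i\zeta_\pm(t-t')}}{t-t'}\,\bar\partial\tilde Z(t')\,dA(t').
\]
Then $Z$ is holomorphic and $Z-\tilde Z=O(\varpi)$. On a unit disc around $t$, $Z$ differs by $O(\varpi(t))$ from the partial sum of order $\lfloor n_*(t)\rfloor$. Cauchy's estimate then gives $\mathcal E(Z)=O(\varpi)$ on a slightly smaller sector.

Apply Lemma \ref{sector}, with $\eta_0$ small. The cone $\Sigma_j(\s)^*$ is spanned by $k$ and $k_-$. All exponents therefore lie within $2\gamma'$ of $\s+\Sigma_j(\s)^*$, and those of the error gain at least $\gamma-2\gamma'$ in rate.

Finally, the regions $\{\s':|\Im\sqrt{\s'}|\le|\Im k|\}$ and $\{\s':|\Im\sqrt{-2\w_j-\s'}|\le|\Im k_-|\}$ are convex and bounded by parabolas. Their tangents at $\s$ have directions $k$ and $k_-$, and $\s+\Sigma_j(\s)^*$ is the intersection of the two exterior half-planes. So $\nu_j\ge\nu_j(\s)$ on this cone.
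\end{proof}

\subsection{One reflection}

\begin{lem}\label{reflection}
Let $v_\star\le\ell\le M+1$, and let $\theta_0$ be a real unit vector. The following holds uniformly for $|c|\le1$ and for $(k,\theta)$ close to $(k_\ell,\theta_0)$ with $\Im k\le-1$.
\begin{itemize}
\item[(i)] $\Psi_j$ and $\cP\Psi_j$ are critical, and $\one_{r_j>\delta'}\cP\Psi_j$ is subcritical for every $\delta'>0$.
\item[(ii)] Let $l\ne j$. For $\e$ small there is $\delta'>0$ such that, on $\{r_l\le\delta'\}$, the function
\[
\Psi_j-c\int_{|\xi|<\e}T_j(k,P/k,\theta)\,n(k,\xi)\,E_l(k',\theta')\,d\xi
\]
is subcritical.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Sigma=\{\Im(kt)\le0,\ \Im t\ge-\Re t/\ell\}\subset\Sigma_j(k^2)$. Below, $o(1)$ refers to $(k,\theta)\to(k_\ell,\theta_0)$. On $\Sigma$ we have $|\Im(kt)|\le(\frac32+o(1))\Re t$, while $\bV_j$ decays like $e^{-2r_j\Re t}$. By Lemma \ref{det} and \eqref{kernel}, the functions
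\[
\phi=(1-\bV_j\bG)^{-1}\bV_j(e^{-ik\theta\cdot x'},0),\qquad\psi=\bG\phi
\]
extend holomorphically to large $t\in\Sigma$, and $\psi$ is bounded.

(i) Write $-\cP\Psi_j=\Pi^++\Pi^-$, the two terms containing $\phi^+$ and $\overline{\phi^-}$ respectively. Both are negligible for large $|y|$. Put $q=B(y)-v_j$ and $r=|q|$. By Lemma \ref{sector}, their exponents are arbitrarily close to numbers $\s_+$ and $-2\w_j-\bar\s_-$ respectively, where
\[
\s_\pm\in k^2\pm\tfrac{r^2}4-2ir+\Sigma^*\qquad\text{or}\qquad\s_\pm\in k^2+k\theta\cdot q\pm\tfrac{r^2}4-2ir+\Sigma_0^* ,
\]
and $\s_+-\s_-=r^2/2$. The first case comes from $\psi$, the second from the plane wave. We claim that
\begin{equation}\label{two}
-a^2/4<\Re\s_-+1\le\Re\s_++1\le a^2/4,
\end{equation}
the last inequality being strict if $r>0$.

In the first case this holds for $r=0$, by the tangency argument above and the computation following \eqref{rays}. It follows for $r>0$. In the second case we may ignore $\Sigma_0^*$. At $(k_\ell,\theta_0)$ we have $\Re\s_++1=|\ell\theta_0+q|^2/4$ and
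\[
a=\ell+\theta_0\cdot q+2r\ \ge\ \ell+r\ \ge\ |\ell\theta_0+q|\ \ge\ |\ell-r| .
\]
For $r>0$ the first two inequalities cannot both be equalities. This gives \eqref{two} at $(k_\ell,\theta_0)$. It persists nearby: by compactness when $r$ is not small, and otherwise because
\[
\sqrt{\s_+}=k+\theta\cdot q/2-ir/k+O(r^2),\qquad\Re(1/k)>0 .
\]

Since $|\w(y)-\w_j|\le r^2/4$, \eqref{two} shows that $\Pi^\pm$ are critical, and subcritical for $r>\delta'$. It also shows that $\nu\ge\nu_0>1$ for the exponents of $\Pi^-$. By Lemma \ref{free}, $\Psi_j=\cG\Pi^++\cG\Pi^-$ is critical, and $\cG\Pi^-$ is subcritical on $\{r_l\le a_0\}$.

(ii) It remains to treat $\cG\Pi^+=ce^{i\Theta_j-ik^2t}\psi^+$. Write $k=\varkappa-i\nu$. We use \eqref{rays} with $\tau_-=1/\ell$ and $\tau_+=\nu/(\varkappa+v/2)$.

On the lower ray, $\psi^+$ and $e^{-iP\cdot x'}$ are bounded. The factor $e^{-it(k^2+1+r_j^2/4)}$ then gives $A_-\ge5\ell/4-o(1)>\ell$.

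On the upper ray, $|e^{-ikt}|=e^{-\nu'\Re t}$ with $\nu'=v/(\ell+v)+o(1)<1$. Moreover $\phi^+$ decays like $e^{-(2-\nu'-o(1))r_j\Re t}$, and $2-\nu'>\nu'$. Thus $\int e^{ik\tilde\theta\cdot x'}\phi^+J\,dy$ converges for all $\tilde\theta$ near the real sphere. For $\tilde\theta$ near $\theta$ it converges on all rays down to the real axis, where it equals $T_j$. By analyticity in $t$ and then in $\tilde\theta$, it always equals $T_j$.

Take $\delta'\ll\delta''\ll\e^2$, and compare $\psi^+=\int G_k(D)\phi^+J\,dy'$ with the integral over $\xi$. In both, the region $r_j(y')>\delta''$ contributes $O(|e^{-ikvt}|e^{-\delta''\Re t/C})$. In the remaining region we use \eqref{weyl}, whose part $|\xi|>\e$ is $O(|e^{-ikvt}|e^{-(v\e^2-C\delta'')\Re t})$. Finally, since $\nu\ge1$, on this ray
\[
|e^{-it((k+v/2)^2+1)}|\le e^{-\Re t/\tau_+}.
\]
Hence $A_+>1/\tau_+>a_0$, as required.
\end{proof}

Assertion (ii) also holds for a soliton with $\w_j=1$, with $R_j$ in place of $\Psi_j$, $k=-i$, and $cT_j$ replaced by $c_je^{i\gamma_j}$. Indeed, the remainder in \eqref{tail} and the part $|\xi|>\e$ of \eqref{weyl} gain a factor $e^{-\Re t/C}$ on all of $\Sigma_0$.

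\begin{proof}[Proof of Proposition \ref{expansion}]
Let $Err(w)=\cP w+f(R+w)-\sum f(R_j)$. By Lemma \ref{reflection}(i), $w_c$ and $\cP w_c$ are critical. By the same lemma and Lemma \ref{products}, $Err(w_c)$ equals, up to a subcritical function,
\[
\sum_l\cV_l^{\delta'}\Big(\sum_{j\ne l}R_j+\sum_{\p\text{ not ending at }l}w_\p-\sum_{\p\text{ ending at }l}I_\p\Big).
\]
For $\delta'$ small this is subcritical, by Lemma \ref{reflection}(ii) and the definition of $c_\p$. Here we use that the incident waves of length above $M+1$ are negligible on $\{r_l\le\delta'\}$.

Suppose now that $w$ is critical and that $Err(w)$ is subcritical with rates at least $a$. Split its part \eqref{rep} as $S_0+\sum_jS_j$, where $S_j$ is the restriction to $\{r_j\le2\delta\}$. Take $S_j'$ from Proposition \ref{leg}, and set $h_1=\cG(S_0+\sum S_j')$. Up to negligible terms,
\[
Err(w+h_1)=\sum_j\cV_j^\delta\cG\Big(S_0+\sum_{l\ne j}S_l'\Big)+f(R+w+h_1)-f(R+w)-\sum_j\cV_j^\delta h_1 .
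\]
By Lemmas \ref{products} and \ref{free}, this is subcritical with rates at least $a+\delta/2$. The required $L^\infty$ bounds follow from \eqref{green} and from $\psi\in H^2$.

After finitely many steps we obtain $w=w_c+\cG F_1$, with $F_1$ as in the statement and $Err(w)$ negligible.

Let $h=u-R-w$. Then $\|h(t)\|_{L^2}=O(e^{-at})$ for some $a>\rho$. By \eqref{GN}, there is $\e_1>0$ such that
\[
\Big\|\Big(\cP+\sum\cV_j\Big)h\Big\|_{L^2}\le C(t)e^{-\e_1t}\|h\|_{L^2}+Ce^{-Mt}.
\]
Repeated use of Lemma \ref{rate} gives $\|h(t)\|_{L^2}=O(e^{-at})$ for all $a<M$. So $F_2=Err(w)+f(u)-f(R+w)$ has the required decay.
\end{proof}

\section{The reflections never stop}

We first show that a soliton scatters every finite combination of plane waves and of their derivatives with respect to the direction.

\begin{lem}\label{amplitude}
Let $\ell\ge v_\star$. The amplitude $T_j$ is holomorphic near $\{k_\ell\}\times\mathbb S^{d-1}\times\mathbb S^{d-1}$. If $\mu\ne0$ is a distribution with finite support on $\mathbb S^{d-1}$, then $\tilde\theta\mapsto\langle\mu,T_j(k_\ell,\tilde\theta,\cdot)\rangle$ is not identically zero.
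\end{lem}

\begin{proof}
By (A1), $g(s)\sim g_0s^n$ with $g_0\ne0$. Put $m=2n\sqrt{\w_j}\ge2$. By \eqref{tail}, $|\bV_j|\le Ce^{-mr}$ and $V_j\sim C'r^{-n(d-1)}e^{-mr}$ with $C'\ne0$. We split
\[
T_j=\widehat{V_j}(k(\theta-\tilde\theta))+T',
\]
where $T'$ is the term containing $H_j(k^2)^{-1}$. It is holomorphic as long as $|\Im(k\theta)|<m$ and $|\Im(k\tilde\theta)|<m$. By rotation invariance, both terms are functions of $z=\theta\cdot\tilde\theta=\cos\varphi$.

The transform $\widehat{V_j}(q)$ is a holomorphic function of $q^2\notin(-\infty,-m^2]$. To see this, split the Bessel function in the radial integral into two Hankel functions for $r>r_0$, and rotate the two contours inside $\Re r>r_0$. It is singular at $q^2=-m^2$: since $V_j$ has constant sign at infinity, a high derivative of $\int e^{sx^1}V_j\,dx$ blows up as $s\uparrow m$.

The first term is therefore holomorphic in $z$ outside the ray $\{1+s/(2k^2):s\ge m^2\}$, and singular at its endpoint $z_*=\cos\varphi_*$. This ray avoids $[-1,1]$, which proves the first assertion.

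Now take $k=k_\ell$, and let $\theta(\varphi)$ parametrize a great circle. Then $|\Im(k\theta(\varphi))|$ is an increasing function of $|\Im\varphi|$ alone. The vectors $k\theta(\pm\varphi_*/2)$ have coordinates $\sqrt{k^2+m^2/4}$ and $\pm im/2$, so
\[
|\Im(k\theta(\pm\varphi_*/2))|^2\le1+m^2/4<m^2 .
\]
Hence $T'$ is holomorphic near the filled ellipse $\mathcal D=\{\cos\varphi:|\Im\varphi|\le|\Im\varphi_*|\}$. By convexity, the ray above meets $\mathcal D$ only at $z_*$. So $T_j=T(z)$ has exactly one singular point in $\mathcal D$, namely $z_*$.

Suppose that $\langle\mu,T_j\rangle\equiv0$. Let $\mu_e\neq0$ be the part of $\mu$ supported at a point $e$, and let $n_0$ be its order. Choose a real unit vector $e'\perp e$ at which the principal symbol of $\mu_e$ is non-zero. Take $\tilde\theta=e\cos\varphi+e'\sin\varphi$.

For a real unit vector $e''\ne e$ and $|\Im\varphi|\le|\Im\varphi_*|$, the number $\tilde\theta\cdot e''$ belongs to $\mathcal D$. At $\varphi=\varphi_*$ it differs from $z_*$, because $\cos\varphi_*$ and $\sin\varphi_*$ are linearly independent over $\R$. Therefore
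\[
\langle\mu_e,T_j\rangle=\sum_{i\le n_0}p_i(\varphi)\,T^{(i)}(\cos\varphi)
\]
extends holomorphically across $\varphi_*$. The $p_i$ are entire, and $p_{n_0}$ is a non-zero multiple of $\sin^{n_0}\varphi$. Thus $T$ solves a linear differential equation which is regular at $z_*$. It extends across $z_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{active}]
For a holomorphic test function $\varphi(k,\theta)$, Laplace's method gives
\[
\sum_{\p\text{ ends at }l,\ \ell_\p=\ell'}\int c_\p\,\varphi(k_\p,\theta_\p)\,e^{-i\lambda(k_\p-k_{\ell'})}d\boldsymbol\xi\ \sim\ \sum_m\lambda^{-m}\langle\mu_m,\varphi\rangle .
\]
Each $\mu_m$ is a finite combination of derivatives at the points $(k_{\ell'},e)$, where $e$ runs over the directions of the $v_l-v_{j'}$.

Multiplying $\varphi$ by $k-k_{\ell'}$ amounts to applying $i\partial_\lambda$. So the first non-zero $\mu_m$, if there is one, annihilates the multiples of $k-k_{\ell'}$, and is a distribution in $\theta$ alone. Lemma \ref{amplitude} then shows that $(l,\ell')$ is active. It remains to prove that some $\mu_m$ is non-zero.

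Write $v_l-v_j=ve$. We only consider the part of $\mu_m$ supported at $(k_{\ell'},e)$. We test it against $\varphi=(k\theta_\perp)^\iota$, where $\iota$ is a multi-index and $\perp$ denotes projection on $e^\perp$. By \eqref{next},
\[
k'=k+v/2-i|\xi|^2h(k,\xi),\qquad h_0:=h(k_\ell,0)=\frac v{2k_{\ell'}},\qquad\Re h_0>0 .
\]
The paths whose previous index is $j$ contribute
\begin{equation}\label{contrib}
\int d\xi\sum_{\p\text{ ends at }j,\ \ell_\p=\ell}\int c_\p T_j(k_\p,P/k_\p,\theta_\p)\,n\,P_\perp^\iota\,e^{-\lambda|\xi|^2h}\,e^{-i\lambda(k_\p-k_\ell)}d\boldsymbol\xi .
\end{equation}
Since $(j,\ell)$ is active and the $s_m$ are analytic, there are $m_j\ge0$ and a polynomial $Q_j\ne0$ such that
\[
S_{j,\ell}\big(\lambda,P(k_\ell,\xi/\sqrt\lambda)/k_\ell\big)=\lambda^{-m_j}(Q_j(\xi)+o(1)).
\]
In \eqref{contrib}, replace $\xi$ by $\xi/\sqrt\lambda$, and expand the dependence of $P,n,h$ on $k_\p$ in powers of $k_\p-k_\ell$. Each such power acts as $i\partial_\lambda$ on $S_{j,\ell}$ and gains a factor $\lambda^{-1}$. Remainders of high order are controlled by \eqref{kp}. Hence \eqref{contrib} equals
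\[
\lambda^{-m_j-\frac{d-1+|\iota|}2}\Big(n(k_\ell,0)\int_{e^\perp}e^{-h_0|\xi|^2}Q_j(\xi)\big(\sqrt{2ik_\ell}\,\xi\big)^\iota d\xi+o(1)\Big).
\]
Multiply the leading coefficients by $x^\iota/\iota!$ and sum over $\iota$. The result is
\[
\tilde Q_j(x)\exp\big(ik_{\ell'}(k_{\ell'}/v-1/2)|x|^2\big),
\]
with a non-zero polynomial $\tilde Q_j$.

Other indices $j'$ contribute at $(k_{\ell'},e)$ only if $v_l-v_{j'}=v'e$ with $v'>0$, and then $v'\ne v$. Inactive pairs contribute $O(\lambda^{-\infty})$. Active pairs give distinct Gaussians, which are linearly independent over the polynomials. So the contributions with the smallest $m_{j'}$ cannot cancel for every $\iota$, and some $\mu_m$ is non-zero.
\end{proof}

\appendix

\section{Confinement implies exponential decay}

\begin{prop}\label{decay}
Let $u$ be as in Theorem \ref{main}. Assume that $\|u(t)\|_{L^2(|x|>c_0|t|)}\to0$ as $t\to-\infty$. Then $e^{s_1(|x|-c|t|)}u\in L^\infty(\R,L^2)$ for some $s_1,c>0$.
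\end{prop}

We may assume $c_0>\max|v_j|$. The time derivative of $\int\min((|x|-c_0t)_+,n)|u|^2$ is bounded by $C\|u\|^2_{H^1(|x|>c_0t)}$, which decays exponentially as $t\to+\infty$. Integrating from $+\infty$ and letting $n\to\infty$, we see that $\int|x||u|^2$ is finite.

Let $(q,p+1)$ be a Strichartz pair, so that $2<q\le p+1$. Set
\[
\cS=L^\infty L^2\cap L^qL^{p+1},\qquad\cN=L^1L^2+L^{q'}L^{(p+1)/p}.
\]
We have $|g(|u|^2)|\le C(|u|^{4/d}+|u|^{p-1})$, and $u$ is bounded in $L^2\cap L^{p+1}$. Hölder's inequality gives, on any space-time set $H$,
\begin{equation}\label{holder}
\|g(|u|^2)z\|_{\cN(H)}\le C\|u\|_{L^qL^{p+1}(H)}^{q-2}\|z\|_{L^qL^{p+1}(H)} .
\end{equation}

\begin{lem}\label{cutoff}
Let $U$ be an $H^1$-bounded solution on $[0,\infty)$ such that $\int|x||U|^2<\infty$ and $\|U(t)\|_{L^2(x^1>0)}\to0$. Let $\chi=\chi(x^1/t)$, where $\chi$ is smooth, vanishes below $1$ and equals $1$ above $2$. Then $\cP(\chi U)\in\cN$ on $[1,\infty)$.
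\end{lem}

\begin{proof}
Fix $\e$ small, and $T_\e$ such that $\|U(t)\|_{L^2\cap L^{p+1}(x^1>0)}\le\e$ for $t\ge T_\e$. Let $Y_n$ be the supremum of $\|U\|_{L^q(I,L^{p+1}(x^1>2^n))}$ over intervals $I\subset[T_\e,\infty)$ of length $\e2^n$. Then $Y_0\le\e$. Strichartz estimates with a cut-off at scale $2^n$, and \eqref{holder}, give
\[
Y_{n+1}\le C\e+C(2Y_n)^{q-1}.
\]
Hence $Y_n\le2C\e$ for all $n$. For large $T$, the interval $[T,2T]$ thus splits into $O(1/\e)$ intervals on which $\|U\|_{L^qL^{p+1}(x^1>t/2)}\le2C\e$. By Hölder's inequality,
\begin{equation}\label{dyadic}
\int_T^{2T}\int_{x^1>t/2}|U|^4+|U|^{p+1}\le C .
\end{equation}

Let $\varphi$ be smooth, convex and zero below $1/2$, with $\varphi''$ compactly supported, $\varphi\ge\chi^2$ and $\varphi''\ge\chi'^2$. Put
\[
\Upsilon(t)=\int t\varphi(x^1/t)|U|^2,\qquad K(t)=\int\varphi''(x^1/t)\big|2\partial_1U-i\tfrac{x^1}tU\big|^2 .
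\]
The virial identity reads
\[
\Upsilon''=\frac Kt+O\Big(t^{-3}+\frac1t\int_{x^1>t/2}|U|^4+|U|^{p+1}\Big),
\]
and $\Upsilon'\to0$ by hypothesis. With \eqref{dyadic} we get $\Upsilon'(t)+\int_t^\infty K\,ds/s\le C/t$. A second integration gives
\[
\|\chi U(t)\|_{L^2}^2+\int_t^\infty K\,\frac{ds}s\le C\,\frac{\log t}t .
\]
Since $\|[\cP,\chi]U\|_{L^2}\le K^{1/2}/t+C/t^2$, the commutator is $O(T^{-1/3})$ in $L^1([T,2T],L^2)$. Strichartz estimates and \eqref{holder} on each of the small intervals give the same bound for $\chi f(U)$ in $\cN$. We sum over dyadic $T$.
\end{proof}

Let $H(c,r)=\{(t,x):x^1+ct>r\}$.

\begin{lem}\label{wedge}
Let $z\in\mathcal C(\R,L^2)$ tend to $0$ as $t\to\pm\infty$, with $\cP z\in\cN$. For $\delta,\ell>0$,
\[
\|z\|_{\cS(H(c,r+\ell))}\le C\sum_\pm\|\cP z\|_{\cN(H(c\pm\delta,r))}+Ce^{-\delta\ell/C}\|\cP z\|_{\cN}.
\]
\end{lem}

\begin{proof}
By the symmetries we may take $c=r=0$ and consider only $t\le0$. Let $m_-$ be the convolution of $\one_{\xi<\delta/4}$ with $(4\pi h)^{-1/2}e^{-\xi^2/4h}$, where $h=\delta/(8\ell)$. Let $m_+=1-m_-$. We view both as Fourier multipliers in $x^1$. Then
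\[
z(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}m_-\cP z\,dt'+i\int_t^\infty e^{i(t-t')\Delta}m_+\cP z\,dt' .
\]
This operator satisfies the Strichartz estimates uniformly, because $m_\pm$ are averages of half-line projections. It remains to gain an exponential factor for sources in $\{x^1\le-\delta|t'|\}$.

Put $\tau=t-t'$. We have $|m_\pm(\xi+is)|\le e^{s^2/4h}m_\pm(\xi)$. Hence, in each integral, the multiplier conjugated by $e^{sx^1}$, $s>0$, has $L^2$ norm at most
\[
\exp\big(\delta\tau s/2+s^2(1+16h^2\tau^2)/4h\big).
\]
For $t\le0$ we have $\ell+\delta|t'|-\delta\tau/2\ge\ell+\delta|\tau|/2$. Optimizing in $s$, the norm from $L^2(x^1\le-\delta|t'|)$ to $L^2(x^1>\ell)$ is at most $e^{-\delta\ell/8}$. This is the gain from $L^1L^2$ to $L^\infty L^2$. The other cases follow by interpolation with the Strichartz estimates for a spatial exponent slightly larger than $p+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
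Let $z$ be $u-R$ multiplied by a cut-off which equals $\chi(x^1/|t|-c_0)$ for $t\le-2$, and equals $1$ where $t\ge-1$ or $x^1\ge(c_0+2)|t|$. By Lemma \ref{cutoff}, applied after a time reversal and a Galilean transformation, $z$ satisfies the hypotheses of Lemma \ref{wedge}.

Let $I=(c_0+2,c_0+3)$ and
\[
Y(\varrho)=\sup\big\{\|z\|_{\cS(H(c,r))}:c\in I,\ r\operatorname{dist}(c,\partial I)\ge\varrho\big\}.
\]
Then $Y(\varrho)\to0$ as $\varrho\to\infty$. On these half-spaces $H$ we have $z=u-R$. Moreover
\[
\|F\|_{\cN(H)}\le C\|z\|_{\cS(H)}^{q-1}+Ce^{-r/C}.
\]
Indeed, for $t\le r/C$ the solitons are exponentially small on $H$ and \eqref{holder} applies. For $t\ge r/C$ we use the exponential convergence.

Fix $\e>0$ such that $\vartheta=(1-\e)^2$ satisfies $\vartheta(q-1)\ge1$. Lemma \ref{wedge}, with $\delta=\e\operatorname{dist}(c,\partial I)$ and $\ell=\e r$, gives
\[
Y(\varrho)\le CY(\vartheta\varrho)^{q-1}+Ce^{-\varrho/C}.
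\]
Take $\e'$ small, then $\varrho_0$ large, then $s$ small. The bound $Y(\varrho)\le\e'e^{-s\varrho}$ holds on $[\varrho_0,\varrho_0/\vartheta]$, and the inequality propagates it to all $\varrho\ge\varrho_0$.

Hence $e^{s'(x^1+ct)}(u-R)\in L^\infty L^2$ for $c=c_0+5/2$ and some $s'>0$. The same holds with any $\pm x^i$ in place of $x^1$, which proves the proposition.
\end{proof}

\section{Two linear lemmas}

The first lemma uses the frequency splitting of Kenig, Ponce and Vega \cite{KPV}.

\begin{lem}\label{division}
Let $\theta$ be a unit vector, let $\Gamma\subset(0,\infty)\times\R$ be open and convex, and let $w\in\mathcal C(\R,L^2)$. Assume that $e^{s\theta\cdot x+at}\cP w\in L^1L^2$ for all $(s,a)\in\Gamma$. If $e^{s\theta\cdot x+at}w\in L^\infty L^2$ for $(s,a)$ in a non-empty open subset of $\Gamma$, then this holds on all of $\Gamma$.
\end{lem}

\begin{proof}
Take $\theta\cdot x=x^1$. Conjugating by the free flow in the other variables reduces the problem to dimension one, with values in a Hilbert space. For $\zeta=\xi+is$, set
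\[
A_\pm(t,\zeta)=-i\int_{\pm\infty}^te^{-i(t-t')\zeta^2}\widehat{\cP w}(t',\zeta)\,dt' .
\]
The function $A_\pm$ is holomorphic where $\pm(a+2\xi s)\ge0$ for some $(s,a)\in\Gamma$. These two domains cover a horizontal strip. Their intersection $\{(s,-2\xi s)\in\Gamma\}$ is connected, and both functions equal $\hat w(t,\zeta)$ on an open part of it. They therefore define a holomorphic extension of $\hat w(t)$ to the strip.

Given $(s,a)\in\Gamma$, use $A_\pm$ according to the sign of $a+2\xi s$. The $L^2$ norm of the extension on $\Im\zeta=s$ is then at most $Ce^{-at}\|e^{sx^1+at'}\cP w\|_{L^1L^2}$. We conclude by the Paley--Wiener theorem.
\end{proof}

\begin{lem}\label{rate}
Let $\rho<a<a'$. If $e^{at}w\in L^2L^2$ and $e^{a't}(\cP+\sum\cV_j)w\in L^1L^2$ near $+\infty$, then $\|w(t)\|_{L^2}=O(e^{-a't})$.
\end{lem}

\begin{proof}
Let $X_a=e^{-at}L^2((T,\infty)\times\Rd)$. Write $\cV_j=e_j\mathcal B_j$ with $e_j=e^{-|x-v_jt|}$, so that $|\mathcal B_j|\le Ce_j$. With $h_j=\mathcal B_jw$, we have $w=w_0+\sum\cG e_jh_j$, where $w_0\in X_{a'}$ and $\|w_0(t)\|_{L^2}=O(e^{-a't})$. Therefore
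\begin{equation}\label{faddeev}
(1-\mathcal B_j\cG e_j)h_j=\mathcal B_jw_0+\sum_{l\ne j}\mathcal B_j\cG e_lh_l .
\end{equation}

In the frame of $R_j$, and acting on $h_j$ and its conjugate, the left-hand side is a Fourier multiplier in time. Its symbol is invertible when $H_j(\s)$ is, hence for $\Im\s\le-a$. It tends to the identity as $|\s|\to\infty$, by Agmon's estimate $\|e^{-|x|}(-\Delta-\s)^{-1}e^{-|x|}\|\le C|\s|^{-1/2}$ \cite{Ag}. So $1-\mathcal B_j\cG e_j$ is invertible on $X_a$ and on $X_{a'}$, uniformly in $T$.

For $l\ne j$, the norm of $e_j\cG e_l$ on these spaces tends to $0$ as $T\to\infty$. Indeed, frequencies above $n$ contribute $O(n^{-1/2})$ by the local smoothing estimate \cite{CS}. For frequencies below $n$, the kernel of $e^{i\tau\Delta}$ is $O_n(\langle\tau\rangle/\langle x\rangle)$, so they contribute $O_n(1/T)$.

For large $T$, \eqref{faddeev} thus has a unique solution in $X_a$, and this solution belongs to $X_{a'}$. The bound on $w$ follows.
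\end{proof}

\end{document}
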